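\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ins}{{\rm in}}
\newcommand{\out}{{\rm out}}

\title{Curie--Weiss asymptotics for the XY model\\ on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract:} We find the limit law of the magnetization of the nearest-neighbor XY model on a torus with $V$ sites, in every dimension $d\ge5$ and throughout the critical window. At inverse temperature $\beta_c+sV^{-1/2}$, where $\beta_c$ is the critical value of $\Z^d$, the total spin divided by $V^{3/4}$ converges to the law on $\R^2$ with density proportional to $\exp(As|x|^2/2-B|x|^4/4)$. This confirms, for the XY model, a prediction of Br\'ezin and Zinn-Justin. The asymptotics of the susceptibility and of the plateau follow, and the critical Binder ratio tends to $\pi/2$. The window is located by comparing the torus with its cover $\Z^d$, as Heydenreich and van der Hofstad did for percolation. The proof needs no small parameter.
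\end{quote}

\section{Introduction}
\subsection{The model}
The XY model on a finite graph assigns a unit vector $\sigma_x\in\R^2$ to each vertex. Its law has density proportional to $\exp(\beta\sum_{xy}\sigma_x\cdot\sigma_y)$ with respect to the uniform measure, where the sum runs over the edges. We write $\ex{\cdot}$ for the expectation and $G(x,y)=\frac12\ex{\sigma_x\cdot\sigma_y}$ for the two-point function.

\paragraph{The XY model on $\Z^d$.} The two-point function of the box $\Lambda_k=[-k,k]^d$ increases with $k$. Its limit is denoted by $G^\Z(x,y)=G^\Z(y-x)$. The susceptibility and the critical value are
\[
\chi_\Z(\beta)=\sum_xG^\Z(x),\qquad \beta_c=\sup\{\beta\colon\chi_\Z(\beta)<\infty\}.
\]
For $d\ge3$ we have $0<\beta_c<\infty$ \cite{FSS}.

\paragraph{The XY model on the torus.} Let $\T=(\Z/r\Z)^d$, with nearest-neighbor edges and $V=r^d$ sites. We identify $\T$ with a box centered at the origin and write $\pi\colon\Z^d\to\T$ for the projection. The two-point function and the susceptibility are $G^\T$ and $\chi_\T(\beta)=\sum_xG^\T(0,x)$. The total spin is $M=\sum_x\sigma_x$.

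\paragraph{Mean-field behavior in high dimensions.} Br\'ezin and Zinn-Justin \cite{BZ} predicted that, for $d>4$, a critical $n$-component spin system on a torus behaves as it does on the complete graph. The critical window should have width $V^{-1/2}$, the total spin should be of order $V^{3/4}$, and its law should be the exponential of a quartic polynomial. Precise forms of this conjecture appear in \cite{MPS,LPS2,LPS}. It is the spin analogue of the Erd\H os--R\'enyi behavior of percolation on high-dimensional tori \cite{HH1,HH2}.

\subsection{Curie--Weiss asymptotics on high-dimensional tori}
For $A,B>0$ and $s\in\R$, let $P_s$ be the probability measure on $\R^2$ given by
\[
P_s(dx)\propto\exp\Big(\frac{As}2|x|^2-\frac B4|x|^4\Big)\,dx .
\]

\begin{theorem}[Limit law of the magnetization]\label{thm:main}
Let $d\ge5$. There are constants $A,B>0$, depending only on $d$, such that the following holds for every $s\in\R$. At $\beta=\beta_c+sV^{-1/2}$, as $r\to\infty$, the vector $X=V^{-3/4}M$ converges to $P_s$ in distribution and with all moments. The constant $A$ is determined by $\chi_\Z(\beta)\sim[A(\beta_c-\beta)]^{-1}$ as $\beta\uparrow\beta_c$.
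\end{theorem}

The theorem has the following consequences for the quantities usually measured in simulations.

\begin{cor}[Susceptibility, plateau and Binder ratio]\label{cor:main}
Let $d\ge5$, $\beta=\beta_c+sV^{-1/2}$ and $f(s)=\frac12\int|x|^2P_s(dx)$. Then $\chi_\T\sim f(s)V^{1/2}$, and
\[
G^\T(0,x)\sim f(s)V^{-1/2}\qquad\text{uniformly for }|x|\ge r/\log r .
\]
At $\beta=\beta_c$ we have $f(0)=(\pi B)^{-1/2}$ and $\ex{|M|^4}/\ex{|M|^2}^2\to\pi/2$.
\end{cor}

\subsection{Discussion and open problems}
For lattice points, $|x|$ is the supremum norm, and $g(x)=(1+|x|)^{2-d}$. We write $f\lesssim h$ if $f\le Ch$, and $f\asymp h$ if also $h\lesssim f$. The letter $e$ denotes a neighbor of the origin, and $*$ denotes convolution.

\paragraph{Earlier work.} For multi-component spins, the quartic law has been proved by renormalization group methods at weak coupling. Michta, Park and Slade \cite{MPS} treat the hierarchical $|\varphi|^4$ model throughout the window. Park \cite{Park} treats the Euclidean $|\varphi|^4$ model at the critical point, on tori of side $L^N$, and states the behavior in the window as a conjecture. The XY model is the opposite, infinite-coupling limit of the two-component model. Duminil-Copin, Markar, Panis and Slade \cite{DMPS} prove near-critical bounds on $\Z^d$ for its spread-out version. For the Ising model, Liu, Panis and Slade \cite{LPS} use random currents to obtain the order of the susceptibility and of the plateau at $\beta_c-CV^{-1/2}$. For the XY model we know of no earlier proof even that $\chi_\T(\beta_c)\asymp V^{1/2}$.

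\paragraph{Comparing the torus with its cover.} The key idea of \cite{HH1,HH2} is to unwrap the torus and compare the two susceptibilities slightly below criticality. Their difference is controlled by a diagram that joins distinct points which are equal modulo $r$, and this places the critical value of $\Z^d$ inside the window of the torus. See also \cite{HMS,LPS}. Section~\ref{sec:window} carries out this comparison for the XY model. Lacking a coupling, we compare the weights in the random walk representation \cite{BFS}. The error is small enough to put $\beta_c$ at the center of the window. The comparison also supplies the two-point estimate on which the later sections rest.

\paragraph{Identifying the law.} Section~\ref{sec:walks} shows that a long walk forgets how it started. Section~\ref{sec:energy} deduces that changing $s$ tilts the law of $X$ by a Gaussian factor. Section~\ref{sec:proof} identifies the law by letting $s\to-\infty$.

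Several ingredients adapt known ideas. Lemma~\ref{lem:gamma} is of Aizenman--Graham type \cite{AG}. Lemma~\ref{lem:exit} concatenates half-space walks in the manner of \cite{HW}. Proposition~\ref{prop:liou} uses the martingale approach to Liouville theorems, cf.\ \cite{KV}. The resulting infinite walk plays the role of the incipient infinite cluster of \cite{Panis}. Lemma~\ref{lem:flow} is a dynamic form of Symanzik's loop expansion \cite{Sym}.

\paragraph{Open problems.} The same law is expected for $d=4$, with logarithmic corrections to the scales, and for free boundary conditions at a shifted critical point \cite{MPS}. We treat neither case. Our proof uses Ginibre's inequality, so it does not cover the Heisenberg model.

\section{The random walk representation}\label{sec:rw}
We first work on a box or a torus. A \emph{profile} is a function $L$ on the vertices with values in $[0,\frac12]$. We write $|L|$ for the size of its support and $\partial_z=\partial/\partial L_z$. The profile shortens the spins to
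\[
\varphi_x=\rho_x\sigma_x,\qquad \rho_x=(1-2L_x)^{1/2}.
\]
Let $Z(L)$ and $\ex\cdot_L$ be the partition function and the expectation for the interaction $\beta\sum\varphi_x\cdot\varphi_y$. Let $t_x$ be the second component of $\varphi_x$, and put
\[
G_L(a,b)=\ex{t_at_b}_L,\qquad \chi_L(a)=\sum_bG_L(a,b),\qquad
U_z(L)=-\partial_z\log Z=\frac{2\beta}{\rho_z^2}\sum_{y\sim z}G_L(z,y).
\]
Integrating out $\sigma_z$ gives a power series in $\rho_z^2$. Hence $U_z$, and each derivative of $G_L(a,b)$ in $L_z$, is bounded uniformly in $L$ and in the graph.

A \emph{walk} $\omega$ is a nearest-neighbor path $(x_0,\dots,x_n)$ together with holding times $\tau_0,\dots,\tau_n>0$. We write $|\omega|=n$, $T=\sum\tau_i$, and $\omega(\tau)$ for the position at time $\tau$. The local time up to time $\tau$ is $L^\omega_\tau$, and $L^\omega=L^\omega_T$. Walks with $L+L^\omega\le\frac12$ have weight
\begin{equation}\label{eq:W}
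W_L(d\omega)=\beta^{n}\,\frac{Z(L+L^\omega)}{Z(L)}\prod_id\tau_i
=\beta^n\exp\Big(-\int_0^TU_{\omega(\tau)}(L+L^\omega_\tau)\,d\tau\Big)\prod_i d\tau_i ,
\end{equation}
and all other walks have weight zero. This weight is invariant under reversal. The joint weight $W_L(d\omega)W_{L+L^\omega}(d\omega')$ of two walks is symmetric in $\omega$ and $\omega'$. We omit the subscript when $L=0$, and $\int_{a\to\cdot}$ indicates a free endpoint.

The results that we take from the literature are collected in one theorem.

\begin{theorem}[Known results]\label{thm:known}\leavevmode
\begin{enumerate}
\item[(a)] \cite{Gin} Write $\sigma_x=(\cos\theta_x,\sin\theta_x)$ and allow edge-dependent couplings $J\ge0$. For integer vectors $k,l$, the function $Z_J^2\Cov_J(\cos k\cdot\theta,\cos l\cdot\theta)$ is a power series in $J$ with nonnegative coefficients.
\item[(b)] \cite{BFS} For a polynomial $F$ in $\varphi$ and $i\in\{1,2\}$,
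\begin{equation}\label{eq:ibp}
\ex{\varphi_a^iF}_L=\sum_b\int_{a\to b}W_L(d\omega)\,\ex{\partial F/\partial\varphi^i_b}_{L+L^\omega}.
\end{equation}
In particular, $G_L(a,b)=\int_{a\to b}W_L(d\omega)$.
\item[(c)] \cite{FSS,MMS}, see also \cite{Sok,EL}. For $\beta<\beta_c$ we have $G^\Z(x)\lesssim g(x)$, and $G^\Z(x)\le G^\Z(y)$ whenever $\|y\|_1\le|x|$.
\end{enumerate}
\end{theorem}

Part (a) is the form in which Ginibre's inequality is proved. Part (b) follows by iterating the divergence theorem on the disc of radius $\rho_a$. Averaging over $y$ in (c), first over a ball and then over shells of width $r/2$, gives
\begin{equation}\label{eq:mms}
G^\Z(x)\lesssim\frac{\chi_\Z}{|x|^{d}},\qquad \sum_{n\ne0}G^\Z(x+rn)\lesssim\frac{\chi_\Z}V\quad(|x|\le r/2).
\end{equation}

By (a), $G_L$ decreases in $L$, $U_z$ decreases in $L_y$ for $y\neq z$, and both increase in $\beta$. Therefore, for $0<\lambda\le1$,
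\begin{equation}\label{eq:mono}
W_{L+L'}\ge W_L\ \text{ on walks avoiding }\supp L',\qquad \lambda^{|\omega|}W_{\beta,L}(d\omega)\le W_{\lambda\beta,L}(d\omega).
\end{equation}
Cutting a walk at time $\tau$ gives the identity
\begin{equation}\label{eq:cut}
\int_{a\to b}W_L(d\omega)\int_0^Tf(\omega(\tau),L^\omega_\tau)\,d\tau=\sum_z\int_{a\to z}W_L(d\omega)\,f(z,L^\omega)\,G_{L+L^\omega}(z,b).
\end{equation}

\begin{lemma}[Basic bounds]\label{lem:basic}
Suppose that $G(a,b)\lesssim\Gamma(a-b)$, where $\Gamma\ge g$ is even and $\Gamma(x+e)\lesssim\Gamma(x)$. Then $G_L(a,b)\lesssim\rho_a^2\Gamma(a-b)$, with a further factor $\rho_b^2$ if $a\ne b$. Moreover,
\begin{gather}
\int_{a\to b}W_L(d\omega)\,\#\{i\colon x_i=z\}\lesssim\Gamma(a-z)\Gamma(z-b),\label{eq:visit}\\
0\le\Cov_L(t_at_b,\varphi_y\cdot\varphi_z)\le G_L(a,y)G_L(b,z)+G_L(a,z)G_L(b,y),\label{eq:leb}\\
0\le-\partial_zG_L(a,b)\lesssim\Gamma(a-z)\Gamma(z-b),\label{eq:lip}\\
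|W_{L+L'}-W_L|(d\omega)\lesssim(W_{L+L'}+W_L)(d\omega)\sum_{i}\sum_{z\in\supp L'}\Gamma(x_i-z)^2 .\label{eq:tv}
\end{gather}
\end{lemma}

\begin{proof}
The factors $\rho_a^2$ and $\rho_b^2$ come from the range of the first and last holding times. For \eqref{eq:visit}, cut the walk after the visit and sum over the remainder, using $G_L\le G$. Visits to several sites are treated in the same way.

For \eqref{eq:leb}, apply \eqref{eq:ibp} to $\varphi^i_y$ and sum over $i$. Walks ending at $z$ contribute at most $\ex{\varphi_y\cdot\varphi_z}_LG_L(a,b)$, and walks ending at $a$ or $b$ give the right-hand side. Next,
\begin{equation}\label{eq:dz}
-\rho_z^2\,\partial_zG_L(a,b)=\beta\sum_{y\sim z}\Cov_L(t_at_b,\varphi_y\cdot\varphi_z)+(\one_{z=a}+\one_{z=b})G_L(a,b).
\end{equation}
This gives \eqref{eq:lip}. It also gives $-\partial_zU_y\lesssim\Gamma(y-z)^2$ for $y\ne z$, and hence \eqref{eq:tv} for walks avoiding $\supp L'$. For all other walks the double sum in \eqref{eq:tv} is at least one.
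\end{proof}

For $\beta<\beta_c$ all of the above extends to $\Z^d$, with $\Gamma=g$, by taking limits of boxes. Indeed, by \eqref{eq:visit} the walks from $a$ with more than $n$ steps have weight $O(\chi_\Z^2/n)$, uniformly in the box.

We will use the following device three times. A \emph{quick passage} follows a given self-avoiding path of $n$ steps, with all holding times at most $\varepsilon$. If $\rho^2\ge2\varepsilon$ on the path, these passages have total weight at least $(c\varepsilon)^n$, since $U$ is bounded.

\begin{lemma}[Divergence of the susceptibility]\label{lem:gamma}
For $d\ge5$ and $\beta<\beta_c$, we have $\chi_\Z(\beta)\asymp(\beta_c-\beta)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:leb}, the function $1/\max_a\chi_{L=0}(a)$ is Lipschitz in $\beta$, uniformly over boxes and tori. Hence $1/\chi_\Z$ is Lipschitz and vanishes at $\beta_c$, which gives the lower bound. For the upper bound it suffices to show that $\partial_\beta\chi\gtrsim\chi^2$ near $\beta_c$, where $\chi=\chi_\Z$.

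Let $\mathcal Y(L)=\sum_{u,v}(G-G_L)(u,v)$. Apply \eqref{eq:ibp} at the origin to $\ex{|\sigma_0|^2t_ut_v}=G(u,v)$, and sum over $u,v$. Since $2\int_{0\to0}W=1$, we obtain
\begin{equation}\label{eq:sumrule}
\int_{0\to0}W(d\omega)\,\mathcal Y(L^\omega)=\int_{0\to\cdot}W(d\omega)\,\chi_{L^\omega}(0).
\end{equation}
The right-hand side is the weight of two walks from $0$. Let one of them begin with a quick passage along a straight line to a site $y$. By \eqref{eq:visit} and \eqref{eq:lip}, the right-hand side is then at least
\[
(c\varepsilon)^{|y|}\chi^2\big(1-C|y|\varepsilon-C|y|^{4-d}\big).
\]
This is at least $c'\chi^2$ if $|y|$ is fixed large and then $\varepsilon$ small.

By the same two bounds, the part of $L^\omega$ outside $\Lambda_K$ contributes $O(K^{4-d}\chi^2)$ to the left-hand side of \eqref{eq:sumrule}. So $\mathcal Y(\frac12\one_{\Lambda_K})\gtrsim\chi^2$ for some fixed $K$. Up to an error $O(K^d\chi)$, this is the decrease of $\sum_{u,v}G(u,v)$ when the couplings that touch $\Lambda_K$ are lowered from $\beta$ to $0$. By Theorem~\ref{thm:known}(a), each derivative along the way is at most $C_K$ times its initial value, which is $\partial_\beta\chi/d$. Thus $\partial_\beta\chi\ge c\chi^2-C\chi$.
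\end{proof}

\section{The torus and its cover}\label{sec:window}
The following comparison ties the window of the torus to $\beta_c$.

\begin{theorem}[The two susceptibilities agree up to the window]\label{thm:window}
Let $d\ge5$. There are $s_0\geq1$ and $\delta=o(V^{-1/2})$ such that, for large $r$ and $\beta\ge\beta_c/2$,
\begin{align}
G^\T(0,x)&\lesssim g(x)+\chi_\Z/V&&\text{if }\beta\le\beta_c-V^{-1/2},\label{eq:plateau}\\
|1/\chi_\T-1/\chi_\Z|&\lesssim\delta+\chi_\Z/V&&\text{if }\beta\le\beta_c-s_0V^{-1/2}.\label{eq:chis}
\end{align}
\end{theorem}

The proof needs to know how much $U$ depends on distant sites.

\begin{lemma}[Leaving a box]\label{lem:exit}
Let $\beta_c/2\le\beta<\beta_c$ and $\supp L\subset\Lambda_k$. Let $E_L(a,b)$ be the $W_L$-weight of the walks on $\Z^d$ from $a$ to $b$ that leave $\Lambda_k$. Uniformly in $\beta$ and $L$, we have $E_L(a,b)\lesssim k^{5/2-d}$ for $a,b\in\Lambda_{k/2}$, and $E_L(a,b)=o(k^{5/2-d})$ for $a,b\in\Lambda_1$.
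\end{lemma}

\begin{proof}
Let $\lambda=1-1/N$ with $2\le N\le\infty$, and define $E^\lambda_L$ with the extra factor $\lambda^{|\omega|}$. For $u$ on the face $\{z_1=k\}$ of $\Lambda_k$, let $\mathsf b(u)$ be the $\lambda^{|\omega|}W_L$-weight of the walks from $a$ to $u$ inside $\Lambda_k$. Let $R$ be the reflection in the plane $\{z_1=k+\frac12\}$.

Take two such walks ending at the same $u$, and join the first to the reversed reflection of the second. The result is a walk from $a$ to $Ra$ that crosses the plane exactly once, so the pair can be recovered from it. Use the profile $L+RL$. By \eqref{eq:mono}, neither half lowers the weight of the other. With \eqref{eq:mms} and Lemma~\ref{lem:gamma},
\[
\lambda\beta\sum_u\mathsf b(u)^2\le G^\Z_{\lambda\beta}(a,Ra)\lesssim\min(k^{2-d},Nk^{-d}).
\]
Now cut a walk at its first exit from $\Lambda_k$ and apply the Cauchy--Schwarz inequality on each face. Since $\sum_ug(u-b)^2\lesssim k^{3-d}$,
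\begin{equation}\label{eq:exit}
E^\lambda_L(a,b)\lesssim k^{5/2-d}\min(1,\sqrt N/k).
\end{equation}
The case $N=\infty$ is the first claim.

For the second claim take $N=\varepsilon k^2$ and write
\begin{equation}\label{eq:mark}
1=\lambda^{|\omega|}+(1-\lambda)\sum_{j<|\omega|}\lambda^j .
\end{equation}
The first term contributes $O(\sqrt\varepsilon\,k^{5/2-d})$ by \eqref{eq:exit}. In the sum, cut the walk after $x_j$. The terms with $x_j\notin\Lambda_{\varepsilon k}$ contribute $\lesssim N^{-1}\chi_\Z(\lambda\beta)(\varepsilon k)^{2-d}\lesssim(\varepsilon k)^{2-d}$. If $x_j\in\Lambda_{\varepsilon k}$, we apply the first claim to the first piece that leaves $\Lambda_k$ and bound the other piece by $g$. These terms contribute $\lesssim N^{-1}(\varepsilon k)^2k^{5/2-d}=\varepsilon k^{5/2-d}$. Let $k\to\infty$ and then $\varepsilon\to0$.
\end{proof}

Let a superscript $\Lambda_k$ refer to the model on the box. By \eqref{eq:mono}, a walk inside $\Lambda_k$ has at least as much weight in the box as on $\Z^d$. For an arbitrary profile $L$ on $\Z^d$, monotonicity allows us to discard the part of $L$ outside $\Lambda_k$. Lemma~\ref{lem:exit} therefore gives, for $a,b\in\Lambda_{k/2}$,
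\begin{equation}\label{eq:box}
0\le G^\Z_L(a,b)-G^{\Lambda_k}_L(a,b)\lesssim k^{5/2-d},\qquad 0\le U^\Z_0(L)-U^{\Lambda_k}_0(L)=o(k^{5/2-d}).
\end{equation}
In the second bound, the factor $\rho_0^{-2}$ is cancelled by the first holding time.

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Let $\delta$ be a uniform bound for the second difference in \eqref{eq:box} with $k=\lfloor r/2\rfloor-1$. Then $\delta=o(V^{-1/2})$, because $d\ge5$. This box embeds in $\T$, and $U^{\Lambda_k}\le U^\T$. Hence $U^\Z_a\le U^\T_{\pi a}+\delta$ whenever the two profiles agree on $a+\Lambda_k$.

\emph{Upper bound on the torus.} For a profile $L$ on $\T$, let $\bar G_L(a,v)=\sum_{n}G^\Z_{L\circ\pi}(a,v+rn)$. Separate the first holding time $\tau$ of the walk on $\Z^d$. Adding $\tau$ at all copies of $a$, and not only at $a$, lowers the two-point function. Thus
\[
\bar G_L(a,v)\ge\int_0^{\rho_a^2/2}d\tau\,e^{-\delta\tau}\,\frac{Z^\T(L+\tau\one_a)}{Z^\T(L)}\Big(\one_{a=v}+\beta\sum_{b\sim a}\bar G_{L+\tau\one_a}(b,v)\Big).
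\]
Iteration gives $\bar G_L(a,v)\ge\int_{a\to v}W^\T_L(d\omega)e^{-\delta T}$. We insert $1=e^{-\delta T}+\delta\int_0^Te^{-\delta\tau}d\tau$ in the expansion of $G^\T_L$ and use \eqref{eq:cut} to get
\begin{equation}\label{eq:unfold}
G^\T_L(a,v)\le\bar G_L(a,v)+\delta\sum_{z\in\T}\bar G_L(a,z)G^\T(z,v).
\end{equation}
Summing over $v$ with $L=0$ gives $1/\chi_\T\ge1/\chi_\Z-\delta$.

Let $\Gamma=g+\chi_\Z/V$ on $\T$. Then $\bar G\lesssim\Gamma$ by \eqref{eq:mms}, and $\Gamma*\Gamma\lesssim(r^2+\chi_\Z)\Gamma$. Since $\delta(r^2+\chi_\Z)\to0$, the last term of \eqref{eq:unfold} can be absorbed, and \eqref{eq:plateau} follows. We also have $\Gamma*\Gamma\lesssim1$. So \eqref{eq:unfold} and \eqref{eq:mms} give, for neighboring or nearby $a,b$,
\begin{equation}\label{eq:TZ}
G^\T_L(a,b)\le G^\Z_{L\circ\pi}(a,b)+\rho_a^2\delta',\qquad U^\T_a(L)\le U^\Z_a(L\circ\pi)+C\delta',
\end{equation}
where $\delta'=C(\delta+\chi_\Z/V)$.

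\emph{Lower bound on the torus.} Let $\omega$ be a walk on $\Z^d$ that does not visit two distinct sites with the same projection. The periodized local time dominates $L^\omega_\tau$ and equals it at $\omega(\tau)$. By \eqref{eq:W} and \eqref{eq:TZ}, the projected walk has at least $e^{-C\delta'T}$ times the weight of $\omega$. We bound the weight of the remaining walks by cutting them at the two sites. This gives
\[
\chi_\T\ge\chi_\Z\Big(1-C\delta'\chi_\Z-C\chi_\Z\sum_{n\ne0}G^\Z(rn)\Big)\ge\chi_\Z(1-C'\delta'\chi_\Z).
\]
If $s_0$ is large, then $C'\delta'\chi_\Z\le\frac12$ by Lemma~\ref{lem:gamma}, and \eqref{eq:chis} follows.
\end{proof}

From now on $\chi=\chi_\T$. We consider sequences $\beta=\beta_r$ such that
\begin{equation}\label{eq:standing}
\beta-\beta_c=O(V^{-1/2})\qquad\text{and}\qquad\chi=O(V^{1/2}).
\end{equation}
Section~\ref{sec:proof} shows that the second condition follows from the first. Statements proved for all such sequences hold uniformly when the constants in \eqref{eq:standing} are fixed.

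Define $G^c_L=\lim_kG^{\Lambda_k}_{L}$ at $\beta_c$, and let $U^c$ and $W^c$ be the corresponding potential and weight. By \eqref{eq:box}, $G^c_L(a,b)$ is uniformly continuous in $L$ for the product topology. We regard a profile on $\T$ as a profile on $\Z^d$ that vanishes outside the centered box.

\begin{cor}[Bounds in the window]\label{cor:window}
Assume \eqref{eq:standing}. Then $\chi\asymp V^{1/2}$ and
\[
G^\T\lesssim\Gamma:=g+\chi/V .
\]
For $\beta\le\beta_c-s_0V^{-1/2}$, the constant in this bound depends only on $d$. For fixed $a,b,z$, the quantities $G^\T_L(a,b)$, $\partial_zG^\T_L(a,b)$ and $U^\T_a(L)$ converge to their critical counterparts, uniformly in $L$. The same convergence holds on $\Z^d$ as $\beta\uparrow\beta_c$.
\end{cor}

\begin{proof}
Let $\beta'=\min(\beta,\beta_c-s_0V^{-1/2})$. Theorem~\ref{thm:window} gives the first two claims at $\beta'$. By \eqref{eq:mark} with $\lambda=\beta'/\beta$,
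\[
G_{\beta,L}(a,b)\le G_{\beta',L}(a,b)+C(\beta-\beta')\sum_{z}\sum_{y\sim z}G_{\beta'}(a,z)G_\beta(y,b).
\]
Young's inequality and \eqref{eq:standing} give $\|G_\beta\|_2\lesssim\|G_{\beta'}\|_2\lesssim1$. So the last term is $O(V^{-1/2})$, which proves the bounds at $\beta$. Together with \eqref{eq:TZ} and \eqref{eq:box}, this places $G^\T_L(a,b)$ within $Ck^{5/2-d}+o(1)$ of $G_L^{\Lambda_k}(a,b)$. The derivatives converge because the second derivatives are bounded. Finally, $G_L(a,b)/\rho_a^2$ is an average of $-\frac12\partial_aG$, so $U$ converges as well.
\end{proof}

We refer to this uniform convergence as \emph{locality}. By Fatou's lemma, $W^c$ inherits \eqref{eq:visit} with $\Gamma=g$, as well as the second bound in \eqref{eq:mono}.

\section{Long walks}\label{sec:walks}
\subsection{Harmonic functions on $\Z^d$}
A \emph{state} $(L,a)$ describes a walk that is about to visit $a$ in the profile $L$. One step is given by the kernel
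\[
(\K u)(L,a)=\beta\sum_{b\sim a}\int_0^{\rho_a^2/2}\frac{Z(L+\tau\one_a)}{Z(L)}\,u(L+\tau\one_a,b)\,d\tau .
\]
Thus $\K^n$ is a measure on $n$-step walks $\gamma$ from $a$, stopped on arrival at their last site $Y$. The state reached is $(L_\gamma,Y)$, where $L_\gamma=L+L^\gamma$. For $\lambda=1-1/N$, let
\[
\nu_{L,a}=(1-\lambda)\sum_{n\ge0}\lambda^n\K^n\big((L,a),\cdot\big).
\]
By \eqref{eq:mono} and Lemma~\ref{lem:gamma}, this measure has bounded mass for the critical kernel on $\Z^d$. Cutting at a visit gives
\begin{equation}\label{eq:nu}
\nu_{L,a}(Y=z)\lesssim N^{-1}g(z-a),\qquad \nu_{L,a}\big[\#\{i\colon x_i=Y-y\}\big]\lesssim g(y).
\end{equation}

Consider the critical kernel and finitely supported profiles. We call $u\ge0$ \emph{harmonic} if it is bounded, $u=\K u$, and
\begin{equation}\label{eq:ulip}
|u(L,a)-u(L',a)|\le C\sum_z|L_z-L_z'|\,g(z-a).
\end{equation}

\begin{prop}[Liouville property]\label{prop:liou}
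There is a translation invariant harmonic function $H\le1$ with $H(0,a)=1$. Every harmonic function is a multiple of $H$.
\end{prop}

\begin{proof}
On $\Z^d$, the functions $\chi_L(a)/\chi_\Z$ lie in $[0,1]$ and satisfy \eqref{eq:ulip}, by \eqref{eq:lip}. They solve $u=\K u+O(1/\chi_\Z)$. By locality, any subsequential limit as $\beta\uparrow\beta_c$ can serve as $H$.

Let $u$ be harmonic, fix $(L,a)$, and write $\nu=\nu_{L,a}$. We first show that, for fixed $b\in\Z^d$,
\begin{equation}\label{eq:det}
\Delta_b:=u(L_\gamma,Y)H(L_\gamma,Y+b)-H(L_\gamma,Y)u(L_\gamma,Y+b)\to0\quad\text{in }L^2(\nu)\text{ as }N\to\infty .
\end{equation}
Put $q=u/(u+H)$ and $\Phi=uq$, with $0/0=0$, and let $n=\|b\|_1$. For any state $\xi$,
\begin{align*}
(\K^n\Phi-\Phi)(\xi)&=\int\K^n(\xi,d\xi')\,(u+H)(\xi')\,\big(q(\xi')-q(\xi)\big)^2\\
&\ge c\int\K^n(\xi,d\xi')\,\big(u(\xi)H(\xi')-H(\xi)u(\xi')\big)^2 .
\end{align*}
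The sequence $\K^j\Phi(L,a)$ is increasing and bounded by $u(L,a)$. So the left-hand side has $\nu$-integral $O(n/N)$.

On the right-hand side, keep only the quick passages along a shortest path from $Y$ to $Y+b$. For these the bracket is $\Delta_b+O(n\varepsilon)$, by \eqref{eq:ulip}. The passages are available unless $\rho^2<2\varepsilon$ somewhere on the path. This exception has $\nu$-measure $O(n\varepsilon)+o(1)$. To see this, cut $\gamma$ at the visit during which $\rho^2$ drops below $2\varepsilon$; that holding time lies in an interval of length $\varepsilon$. The term $o(1)$ accounts for $Y$ being close to $\supp L$. Altogether,
\[
\nu[\Delta_b^2]\lesssim n(c\varepsilon)^{-n}N^{-1}+n^2\varepsilon^2+n\varepsilon+o(1),
\]
which proves \eqref{eq:det}.

Let $h(x)=u(0,x)$. By \eqref{eq:nu} and \eqref{eq:ulip}, we may replace $L_\gamma$ by $0$ in the two factors at $Y+b$. The cost in $L^1(\nu)$ is $O(|b|^{4-d})+o(1)$. Since $u(L,a)=\nu[u(L_\gamma,Y)]$, we obtain
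\begin{equation}\label{eq:mean}
u(L,a)=\nu_{L,a}\big[H(L_\gamma,Y)\,h(Y+b)\big]+O(|b|^{4-d})+o(1).
\end{equation}
Take $L=0$. By translation invariance, the main term is the same for $(a+e,b)$ as for $(a,b+e)$. Letting $N\to\infty$ and then $|b|\to\infty$ shows that $h$ is constant. Then \eqref{eq:mean} gives $u=hH$.
\end{proof}

Put $\|L\|=\sum_zL_zg(z)$. By \eqref{eq:ulip}, $H$ extends to all profiles of finite norm, and it still satisfies $H=\K H$.

\subsection{One long walk on the torus}
We assume \eqref{eq:standing} and put $\ell=r/\log r$. Then $\ell^{2-d}=o(V^{-1/2})$ and $\ell^d=o(V)$. A sequence of profiles $L=L^{(r)}$ on $\T$ is \emph{tame} if
\[
|L|=O(V^{1/2})\qquad\text{and}\qquad\lim_{K\to\infty}\limsup_{r\to\infty}\sum_{z\in\supp L\setminus\Lambda_K}g(z)=0 .
\]
Suppose that a bounded error term tends to zero along every tame sequence. Then it also tends to zero in mean for random profiles that satisfy these two conditions in expectation. Otherwise Markov's inequality would produce a tame sequence along which it does not. We use this remark without further comment.

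\begin{prop}[One walk]\label{prop:one}
Let $a$ be fixed, $L$ tame and $|v|\ge\ell$. Then
\[
G_L(a,v)=H(L,a)\,\chi_L(v)/V+o(V^{-1/2}).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a local statement.} Suppose that $L^1$ vanishes on a growing box around $x$, and that $|x-v|\ge\ell/2$. Center the coordinates at $x$. The functions $(L',a)\mapsto V^{1/2}G_{L^1+L'}(a,v)$ are precompact. By Corollary~\ref{cor:window} and \eqref{eq:lip}, every limit point is harmonic. The same is true of $\chi_{L'}(a)/\chi$. By Proposition~\ref{prop:liou},
\begin{equation}\label{eq:local}
V^{1/2}G_{L^1+L'}(a,v)=H(L',a)\,V^{1/2}G_{L^1}(x,v)+o(1),\qquad \chi_{L'}(a)/\chi=H(L',a)+o(1),
\end{equation}
uniformly for $a$ and $\supp L'$ in a fixed box around $x$.

\emph{Step 2: a mean value property.} Take $N=r^2\log r$, so that $r^2\ll N\ll V^{1/2}$. Let $\nu$ now refer to the torus, and put $\Gamma_N=g+N/V$. By \eqref{eq:mono} and \eqref{eq:plateau}, $\nu$ has bounded mass, and \eqref{eq:nu} holds with $\Gamma_N$ in place of $g$.

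Split $L=L^0+L^1$ with $L^0=L\one_{\Lambda_K}$, and define
\[
h(z)=V^{1/2}G_{L^1}(z,v)\,\one_{|z-v|\ge\ell/2},\qquad \Pi(a)=\sum_{z\in\supp L^1}g(z-a).
\]
The function $h$ is bounded. We claim that, for fixed $a$,
\begin{equation}\label{eq:jump}
V^{1/2}G_{L^0+L^1}(a,v)=\nu_{L^0,a}\big[\chi^{-1}\chi_{L^0+L^\gamma}(Y)\,h(Y)\big]+O(\Pi(a))+o(1).
\end{equation}
We also claim \eqref{eq:jump} with $L^0$ replaced by $0$, uniformly over all $a$ with $|a-v|\ge\ell/2$.

First, $G_L(a,v)-\nu_{L,a}[G_{L_\gamma}(Y,v)]$ is the weight of the walks from $a$ to $v$ with the factor $\lambda^{|\omega|+1}$. It is therefore $O(\Gamma_N(a-v))=o(V^{-1/2})$. Second, the event $|Y-v|<\ell/2$ may be discarded, because
\begin{equation}\label{eq:source}
\frac1N\sum_z\Gamma_N(z-a)\big(\one_{|z-v|<\ell}+V^{1/2}g(z-v)\big)\lesssim\frac{r^2}N+\frac{\ell^d}V+\frac{V^{1/2}\ell^{4-d}}N+\frac{r^2}{V^{1/2}}\to0 .
\end{equation}
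The integrand is now bounded. Third, by \eqref{eq:tv} and $\Gamma_N*\Gamma^2\lesssim\Gamma_N$, replacing $\nu_{L,a}$ by $\nu_{L^0,a}$ costs $O(\Pi(a)+|L|N/V)=O(\Pi(a))+o(1)$.

Next, remove from $L^0+L^\gamma$ everything outside $Y+\Lambda_{K'}$. By \eqref{eq:lip} and \eqref{eq:source}, the mean change of $V^{1/2}G_{L_\gamma}(Y,v)$ is at most a constant times
\[
\frac1N\sum_z\Gamma_N(z-a)V^{1/2}\Gamma(z-v)\sum_{|y|>K'}\Gamma_N(y)\Gamma(y)+o(1)\lesssim K'^{\,4-d}+o(1).
\]
The same bound holds for $\chi^{-1}\chi_{L^0+L^\gamma}(Y)$. We may assume that $\Pi(a)\le1$. Then, outside an event of measure $o(1)$, the distance from $Y$ to $\supp L^1$ tends to infinity. Both formulas in \eqref{eq:local} thus apply at $x=Y$. Letting $K'\to\infty$ gives \eqref{eq:jump}.

\emph{Step 3: $h$ is almost constant.} Let $p(x)=\nu_{0,0}[\chi^{-1}\chi_{L^\gamma}(Y);Y=x]$. Its total mass is $1-O(N/\chi)$. Also $p\lesssim\Gamma_N/N$, so $p\le C/V$ after removing a part of mass $O(r^2/N)=o(1)$.

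Let $\|\cdot\|_2$ now be the norm for the uniform probability measure on $\T$, and put $\phi(x)=\|h(\cdot+x)-h\|_2$. The average of $\Pi$ is $O(|L|r^2/V)=o(1)$. Hence \eqref{eq:jump} gives $\|h-\sum_xp(x)h(\cdot+x)\|_2\to0$, and therefore $\sum_xp(x)\phi(x)^2\to0$. Step 1, applied at typical sites, gives $\phi(e)\to0$.

For fixed $\varepsilon>0$ and large $r$, the symmetric set $\{\phi\le\varepsilon\}$ thus has at least $cV$ elements and contains the unit vectors. Its Cayley graph is connected and has degree at least $cV-1$, so its diameter is at most $3/c$. Since $\phi$ is subadditive, $\max\phi\le3\varepsilon/c$. So $h$ is within $o(1)$, in $\|\cdot\|_2$, of its average. By \eqref{eq:lip}, that average is $V^{-1/2}\chi_L(v)+o(1)$.

The bound $\nu(Y=z)\lesssim\Gamma_N(z-a)/N$ now allows us to replace $h$ by its average in \eqref{eq:jump}. The remaining integral is $\chi_{L^0}(a)/\chi+o(1)=H(L^0,a)+o(1)$. Let $K\to\infty$ and use tameness.
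\end{proof}

\subsection{Two long walks on the torus}
Since $H$ is harmonic, the measures $\K^n((L,a),d\gamma)H(L_\gamma,Y)$ are consistent. They define a measure $\mu_{L,a}$ on infinite walks in $\Z^d$, of mass $H(L,a)$.

By \eqref{eq:visit}, the walks from $a$ to $z$ with at least $n$ steps have weight $\lesssim\min(\Gamma(z-a),1/n)$, because $\Gamma*\Gamma\lesssim1$. So the local time accumulated after step $n$ has expected norm at most
\begin{equation}\label{eq:tail}
\varepsilon_n=C\sum_zg(z)\min\big(g(z-a),1/n\big),
\end{equation}
which tends to zero. For a bounded function $f$ that is uniformly continuous for $\|\cdot\|$, define
\[
\D_{a,b}[f](L)=\int\mu_{L,a}(d\omega)\,f(L+L^\omega)\,H(L+L^\omega,b).
\]
Stopping the walk after $n$ steps gives uniformly continuous functions of $L$. They converge uniformly by \eqref{eq:tail}, so $\D_{a,b}[f]$ is uniformly continuous. On the torus, put
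\[
\bar D_L(u,v)=\frac1V\int_{u\to\cdot}W_L(d\omega)\,\chi_{L+L^\omega}(v)=\bar D_L(v,u)=O(1).
\]

\begin{prop}[Two walks]\label{prop:two}
Let $a,b$ be fixed, $L$ tame and $|u|,|v|\ge\ell$. Then
\[
V\int_{a\to u}W_L(d\omega)\,f(L+L^\omega)\,G_{L+L^\omega}(b,v)=\D_{a,b}[f](L)\,\bar D_L(u,v)+o(1).
\]
\end{prop}

\begin{proof}
The measure $V^{1/2}W_L$ on walks from $a$ to $u$ has bounded mass. By \eqref{eq:visit}, $L+L^\omega$ is tame in expectation under it. So Proposition~\ref{prop:one} replaces $G_{L+L^\omega}(b,v)$ by $H(L+L^\omega,b)\chi_{L+L^\omega}(v)/V$.

Let $\gamma$ be the first $n$ steps of $\omega$. The bound \eqref{eq:tail} holds under this measure too, up to $o(1)$. Hence, with an error that is small for large $n$, the left-hand side equals
\[
\int\K^n((L,a),d\gamma)\,f(L_\gamma)H(L_\gamma,b)\int_{Y\to u}W_{L_\gamma}(d\omega')\,\chi_{L_\gamma+L^{\omega'}}(v).
\]
Exchanging the order of the two walks turns the inner integral into
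\[
\int_{v\to\cdot}W_{L_\gamma}(d\omega'')\,G_{L_\gamma+L^{\omega''}}(Y,u).
\]
Under $V^{-1/2}W_{L_\gamma}$, the expected norm of $L^{\omega''}$ is $\lesssim(g*\Gamma)(v)\to0$. A second use of Proposition~\ref{prop:one} shows that the inner integral is $H(L_\gamma,Y)\bar D_{L_\gamma}(v,u)+o(1)$. By \eqref{eq:lip} and \eqref{eq:tv}, $\bar D_{L_\gamma}=\bar D_L+o(1)$. By locality, $\K^n$ converges to the critical kernel. Finally let $n\to\infty$.
\end{proof}

\section{The energy in the critical window}\label{sec:energy}
We continue to assume \eqref{eq:standing}, and write
\[
O=\varphi_0\cdot\varphi_e,\qquad Q=\Big|V^{-1}\sum_x\varphi_x\Big|^2,\qquad S=\sum_xt_x .
\]
The aim of this section is to show that the edge energy $O$ is correlated with the magnetization as if it were a multiple of $Q$.

\begin{prop}[Energy and magnetization]\label{prop:energy}
There is a constant $\kappa$, depending only on $d$, such that for each $k\ge1$,
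\[
\Cov(O-\kappa Q,\,S^{2k})=o\big(V^{3k/2-1/2}\big).
\]
\end{prop}

For $F=O$ or $F=Q$, formula \eqref{eq:ibp} gives
\begin{equation}\label{eq:insert}
\Cov_L(F,t_ut_v)=D^F_L(u,v)+\int_{u\to v}W_L(d\omega)\big[\ex F_{L+L^\omega}-\ex F_L\big].
\end{equation}
Here $D^Q_L=2\bar D_L/V$, and
\[
D^O_L(u,v)=\int_{u\to0}W_L(d\omega)\,G_{L+L^\omega}(e,v)+\int_{u\to e}W_L(d\omega)\,G_{L+L^\omega}(0,v).
\]
By \eqref{eq:lip},
\begin{equation}\label{eq:psi}
0\le\Psi_z:=-\partial_z\ex O_L\lesssim\Gamma(z)^2,\qquad 0\le-\partial_z\ex Q_L\lesssim(\chi/V)^2 .
\end{equation}
Let $\Psi^c_z\lesssim g(z)^2$ be the critical counterpart of $\Psi_z$, and define
\[
\kappa_e(L)=\frac12\Big(\D_{0,e}[1]+\D_{e,0}[1]-\sum_z\D_{z,z}[\Psi^c_z]\Big)(L),\qquad\kappa=\kappa_e(0).
\]
The sum converges uniformly, so $\kappa_e$ is bounded and uniformly continuous. We split a local time as $L^\omega=L^\omega_\ins+L^\omega_\out$, into its parts inside and outside $\Lambda_\ell$.

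\begin{lemma}[The local vertex]\label{lem:vertex}
Let $L$ be tame and $|u|,|v|>2\ell$. Let $L'$ be a profile, possibly depending on $\omega$, with $L'+L^\omega_\ins\le\frac12$ and $\|(L'-L)\one_{\Lambda_\ell}\|\to0$ uniformly. Then
\[
D^O_L(u,v)+\int_{u\to v}W_L(d\omega)\big[\ex O_{L'+L^\omega_\ins}-\ex O_{L'}\big]=\frac{2\kappa_e(L)\bar D_L(u,v)+o(1)}V .
\]
The same holds for $Q$, with $1$ in place of $\kappa_e(L)$. After summation over all $u,v\in\T$, both formulas hold with error $o(V)$.
\end{lemma}

\begin{proof}
The bracket equals $-\int_0^T\one_{\omega(\tau)\in\Lambda_\ell}\,\Psi_{\omega(\tau)}(L'+L^\omega_{\tau,\ins})\,d\tau$. By \eqref{eq:visit} and \eqref{eq:psi}, the sites $z\in\Lambda_\ell\setminus\Lambda_K$ contribute $\lesssim V^{-1}(K^{4-d}+\ell^d/V)$.

For $z\in\Lambda_K$, locality replaces the integrand by $\Psi_z^c(L+L^\omega_\tau)$. By \eqref{eq:cut}, the contribution of $z$ becomes
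\[
-\int_{u\to z}W_L(d\omega)\,\Psi^c_z(L+L^\omega)\,G_{L+L^\omega}(z,v).
\]
Reverse the walk and apply Proposition~\ref{prop:two}, both here and in $D^O_L$. Then let $K\to\infty$.

For $Q$, the integral is $O(\ell^dV^{-2})=o(1/V)$. In the summed version, pairs with $u$ or $v$ in $\Lambda_{2\ell}$ contribute $\lesssim\chi\sum_{u\in\Lambda_{2\ell}}\Gamma(u)=o(V)$.
\end{proof}

Lemma~\ref{lem:vertex} does not control the distant part of the walk. The next lemma shows that this part has no effect on
\[
\tilde O=O-\kappa Q,\qquad \psi(\beta,L)=\ex{\tilde O}_{\beta,L}.
\]

\begin{lemma}[Distant profiles are invisible]\label{lem:flow}
If $L$ vanishes on $\Lambda_\ell$ and $|L|=O(V^{1/2})$, then
\[
\psi(\beta,L)=\psi(\beta,0)+o(V^{-1/2}).
\]
\end{lemma}

\begin{proof}
Such profiles are tame, and $\|L\|\to0$. We have
\[
\partial_\beta\psi=\sum_z\sum_{y\sim z}\Cov_L(\tilde O,t_zt_y).
\]
Consider first the terms with $z\in\Lambda_{2\ell+1}$. By \eqref{eq:dz}, \eqref{eq:psi} and locality, their sum differs by $o(1)$ from its value $c_r(\beta)$ at $L=0$. To the other terms we apply \eqref{eq:insert} and Lemma~\ref{lem:vertex} with $L'=L+L^\omega_\out$. The main terms for $O$ and $\kappa Q$ cancel. What remains is
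\begin{equation}\label{eq:gen}
\partial_\beta\psi=c_r(\beta)+\mathcal A_\beta\psi+o(1),
\end{equation}
where
\[
\mathcal A_\beta\psi(L)=\sum_{z\notin\Lambda_{2\ell+1}}\sum_{y\sim z}\int_{z\to y}W_L(d\omega)\big[\psi(\beta,L+L^\omega_\out)-\psi(\beta,L)\big].
\]
The error in \eqref{eq:gen} is uniformly $o(1)$ on $\{|L|\le CV^{1/2}\}$, for every $C$. By \eqref{eq:visit} and \eqref{eq:psi}, it is bounded for all $L$ that vanish on $\Lambda_\ell$.

The operator $\mathcal A_\beta$ generates a Markov jump process on such profiles. Fix a large $K$ and put $\varepsilon=KV^{-1/2}$. Let $(L(\tau))_{\tau\le\varepsilon}$ start at $L$ and have generator $\mathcal A_{\beta-\tau}$ at time $\tau$. By \eqref{eq:visit}, its support grows at mean rate $O(V)$. So $\E|L(\varepsilon)|\lesssim KV^{1/2}$, with a constant that does not depend on $K$. Dynkin's formula and \eqref{eq:gen} give
\[
\psi(\beta,L)=\E\,\psi(\beta-\varepsilon,L(\varepsilon))+\int_{\beta-\varepsilon}^\beta c_r+o(V^{-1/2}).
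\]
At $\beta-\varepsilon$, the bound \eqref{eq:plateau} gives $\Gamma\lesssim K^{-1}V^{-1/2}$ outside $\Lambda_\ell$, for large $r$. Hence \eqref{eq:psi} yields
\[
\E\big|\psi(\beta-\varepsilon,L(\varepsilon))-\psi(\beta-\varepsilon,0)\big|\lesssim KV^{1/2}\cdot K^{-2}V^{-1}=K^{-1}V^{-1/2}.
\]
Subtract the same formula for $L=0$, and let $K\to\infty$.
\end{proof}

Let $W^{(k)}_L$ be the joint weight of $k$ walks $\omega_1,\dots,\omega_k$ whose endpoints are all free. Let $w_k(L)$ be its total mass, and $w_k=w_k(0)$. By \eqref{eq:ibp},
\begin{equation}\label{eq:moments}
\ex{S^{2k}}_L=(2k-1)!!\,w_k(L),\qquad w_k(L)\le(V\chi)^k .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Write $\mathbb L$ for the total local time of the walks being integrated. Repeated use of \eqref{eq:ibp} gives
\[
\frac{\Cov(\tilde O,S^{2k})}{(2k-1)!!}=\int W^{(k)}\big[\psi(\beta,\mathbb L)-\psi(\beta,0)\big]+k\int W^{(k-1)}\sum_{u,v}\big(D^O_{\mathbb L}-\kappa D^Q_{\mathbb L}\big)(u,v).
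\]
Under $V^{-3k/2}W^{(k)}$, the variable $V^{-1/2}|\mathbb L|$ has bounded second moment. By Lemma~\ref{lem:flow} and \eqref{eq:psi}, the difference $\psi(\beta,\mathbb L_\out)-\psi(\beta,0)$ therefore contributes $o(V^{3k/2-1/2})$.

We pass from $\mathbb L_\out$ to $\mathbb L$ by adding the inner parts of the walks one at a time. For the $j$th increment, use the symmetry of $W^{(k)}$ to integrate $\omega_j$ last. The other $k-1$ walks form a profile $L$ that is tame in expectation, with expected norm $o(1)$. Apply the summed form of Lemma~\ref{lem:vertex}, with $L'=\mathbb L_\out+\sum_{i<j}L^{\omega_i}_\ins$. It shows that this increment cancels one of the $k$ copies of the last term, up to $w_{k-1}\cdot o(V)=o(V^{3k/2-1/2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec:proof}
We need one more estimate, which describes the lower end of the window. Put
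\[
\alpha=\chi V^{-1/2},\qquad m_k=w_k/(V\chi)^k\le1 .
\]
The second component of $X$ then has moments $\ex{X_2^{2k}}=(2k-1)!!\,\alpha^km_k$.

\begin{lemma}[The first correction to the Gaussian moments]\label{lem:deep}
There are constants $c>0$ and $B\ge0$, depending only on $d$, with the following property. If $s\le-s_0$ and $k$ are fixed and $k\alpha^2\le c$, then
\[
m_{k+1}/m_k=1-2Bk\alpha^2+O(k^2\alpha^4)+o(1).
\]
The constant in $O(\cdot)$ depends only on $d$. If $\kappa>0$, then $B>0$.
\end{lemma}

\begin{proof}
Let $\Xi(L)=\ex{S^2}_L$ and $\Theta_z=-\partial_z\Xi$. Then $\Xi(0)=V\chi$, and $0\le\Theta_z\lesssim\chi^2$ by \eqref{eq:lip}. Let $\E_k$ be the expectation for $W^{(k)}/w_k$. We have
\begin{equation}\label{eq:ratio}
1-m_{k+1}/m_k=\E_k[\Xi(0)-\Xi(\mathbb L)]/(V\chi).
\end{equation}
By \eqref{eq:visit}, $\E_k|\mathbb L|\lesssim k\chi\,m_{k-1}/m_k$. Induction on $k$ gives $m_{k+1}/m_k=1-O(k\alpha^2)$ and $\E_k|\mathbb L|\lesssim k\chi$, as long as $k\alpha^2\le c$. In the same way,
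\begin{equation}\label{eq:Dsum}
\frac1V\sum_{u,v}\bar D_L(u,v)=\frac{w_2(L)}{V^2}=\chi^2\big(1+O(\alpha^2+\chi|L|/V)\big).
\end{equation}

Next we compute $\Theta_0(L)$ for tame $L$. By \eqref{eq:dz},
\[
\rho_0^2\,\Theta_0(L)=\beta\sum_e\Cov_L(\varphi_0\cdot\varphi_e,S^2)+O(\chi).
\]
Sum \eqref{eq:insert} over $u,v$ and apply Lemma~\ref{lem:vertex} with $L'=L$. The outer part of the walk contributes $\lesssim\chi^2\sum_{z\notin\Lambda_\ell}\Gamma(z)^2\lesssim\chi^2\alpha^2$. With $\vartheta(L)=2\beta_c\rho_0^{-2}\sum_e\kappa_e(L)$, we get from \eqref{eq:Dsum} that
\begin{equation}\label{eq:theta}
\rho_0^2\,\Theta_0(L)=\chi^2\big(\rho_0^2\,\vartheta(L)+O(\alpha^2+\chi|L|/V)+o(1)\big).
\end{equation}
The function $\vartheta$ does not depend on $s$, and $\alpha\to0$ as $s\to-\infty$. So \eqref{eq:theta} shows that $0\le\vartheta\lesssim1$. Define
\[
2B=\D_{0,0}[\vartheta](0).
\]
The function $\vartheta$ is uniformly continuous on $\{\rho_0^2\ge\varepsilon\}$. Both $H(L,0)$ and $G_L(0,\cdot)$ carry a factor $\rho_0^2$. Hence Proposition~\ref{prop:two} applies to $f=\vartheta$ after a cutoff whose effect is $O(\varepsilon)$.

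In \eqref{eq:ratio}, add the walks one at a time, and integrate $\omega_j$ last in the $j$th increment. Let $L'$ be the local time of the other walks, and $L''\le L'$ that of the earlier ones. By \eqref{eq:cut} and reversal, this increment contributes
\[
\frac1{w_k}\int W^{(k-1)}\sum_z\int_{z\to\cdot}W_{L'}(d\omega)\,\Theta_z(L''+L^\omega)\,\chi_{L'+L^\omega}(z)
\]
to the expectation in \eqref{eq:ratio}. Seen from a uniformly chosen $z$, the profile $L'$ has expected norm $O(|L'|r^2/V)=o(1)$. We insert \eqref{eq:theta}, using $\chi_L(z)\lesssim\rho_z^2\chi$ for its error terms. Then we sum Proposition~\ref{prop:two} over the two endpoints and use \eqref{eq:Dsum}. The contribution is
\[
\frac{w_{k-1}}{w_k}\,V\chi^4\big(2B+O(k\alpha^2)+o(1)\big)=\chi^3\big(2B+O(k\alpha^2)+o(1)\big).
\]
There are $k$ such terms, and $\chi^3/(V\chi)=\alpha^2$. This proves the expansion.

If $\kappa>0$, then $\vartheta(L)H(L,0)$ is bounded below near $L=0$. It remains to see that $\mu_{0,0}(\|L^\omega\|<\varepsilon)>0$ for every $\varepsilon>0$. Start the walk with a quick passage to a distant site $y$, with very short holding times. The continuation has mass at least $\frac12$, by \eqref{eq:ulip}, and its expected norm is $O(|y|^{4-d})$. Markov's inequality completes the proof.
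\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s^*$ be the supremum of those $s$ for which \eqref{eq:standing} holds at $\beta_c+sV^{-1/2}$. Theorem~\ref{thm:window} gives $s^*\ge-s_0$. Put $A=2d\kappa$.

\emph{Changing $s$ tilts the law.} Let $q_k(s)=\ex{|X|^{2k}}$. By rotation invariance, $q_k$ is a fixed multiple of $\ex{X_2^{2k}}$. So \eqref{eq:moments} gives $q_k\le C^kk!$, locally uniformly in $s<s^*$. We have $\partial_s\ex F=dV^{1/2}\Cov(O,F)$ for functions $F$ of $|X|$, and $V^{1/2}Q=|X|^2$. Proposition~\ref{prop:energy} therefore gives
\begin{equation}\label{eq:ode}
q_k'=\tfrac A2\,(q_{k+1}-q_1q_k)+o(1),
\end{equation}
locally uniformly in $s<s^*$.

Every sequence of values of $r$ has a subsequence along which all $q_k$ converge locally uniformly. The limits are the moments of rotation invariant laws $\tilde P_s$, and they solve \eqref{eq:ode} without the error term. With $\zeta=\exp(\frac A2\int q_1\,ds)$, this equation reads $(\zeta q_k)'=\frac A2\zeta q_{k+1}$. By the bound on $q_k$, the Taylor series in $s$ converge. Hence there is a measure $\mathfrak m$ on $\R^2$ such that
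\[
\tilde P_s(dx)\propto e^{As|x|^2/2}\,\mathfrak m(dx)\qquad(s<s^*).
\]
From here on, $\alpha(s)$ and $m_k$ denote the limits along this subsequence.

Since $q_1=2\alpha$ and $q_2=8\alpha^2m_2$, equation \eqref{eq:ode} gives
\[
(1/\alpha)'=-A(2m_2-1)=-A\big(1+O(\alpha^2)\big)\qquad\text{as }s\to-\infty .
\]
By \eqref{eq:chis} and Lemma~\ref{lem:gamma}, $\alpha\asymp1/|s|$. So $A>0$, and hence $B>0$. Moreover, for some $c_0\in\R$,
\begin{equation}\label{eq:c0}
1/\alpha(s)=-As+c_0+O(1/|s|),
\end{equation}
where the constant in $O(\cdot)$ depends only on $d$.

\emph{The law is quartic.} By Lemma~\ref{lem:deep}, $m_k=\exp(-B\alpha^2k^2+O(\alpha))$ for $k=O(1/\alpha)$. For $y\in\R^2$,
\[
e^{-|y|^2/(2\alpha)}\int e^{y\cdot x/\alpha}\,\tilde P_s(dx)=e^{-|y|^2/(2\alpha)}\sum_{k\ge0}\frac1{k!}\Big(\frac{|y|^2}{2\alpha}\Big)^km_k .
\]
The right-hand side is the average of $m_k\le1$ over a Poisson variable $k$ with mean $|y|^2/(2\alpha)$. As $s\to-\infty$, it converges to $e^{-B|y|^4/4}$, locally uniformly in $y$. By \eqref{eq:c0}, the left-hand side is a constant multiple of
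\[
\alpha^{-1}\int e^{-|x-y|^2/(2\alpha)}\,e^{(c_0+o(1))|x|^2/2}\,\mathfrak m(dx).
\]
As a density in $y$, this converges vaguely to a multiple of $e^{c_0|y|^2/2}\mathfrak m(dy)$. That measure is therefore proportional to $e^{-B|y|^4/4}dy$. We conclude that $\tilde P_s=P_{s-c_0/A}$.

\emph{The window is centered at $\beta_c$.} Put $\eta(\varepsilon)=1/\chi_\Z(\beta_c-\varepsilon)$. By \eqref{eq:chis} and \eqref{eq:c0}, along our subsequence and for large $K$,
\begin{equation}\label{eq:center}
V^{1/2}\,\eta(KV^{-1/2})=AK+c_0+O(1/K)+o(1).
\end{equation}
Given any $\varepsilon_n\downarrow0$, choose $r_n$ with $\varepsilon_nr_n^{d/2}\to K$, and extract a subsequence as above. Subtracting \eqref{eq:center} at $K$ from \eqref{eq:center} at $2K$ removes $c_0$. This gives
\[
\limsup_{\varepsilon\downarrow0}\Big|\frac{\eta(2\varepsilon)-\eta(\varepsilon)}\varepsilon-A\Big|\lesssim K^{-2}.
\]
Let $K\to\infty$ and sum over dyadic scales, using $\eta(0)=0$. We obtain $\eta(\varepsilon)\sim A\varepsilon$. Now \eqref{eq:center} says that $c_0=O(1/K)$ for all large $K$, so $c_0=0$. All subsequential limits thus agree, and $X$ converges to $P_s$, with all moments, for $s<s^*$.

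\emph{The whole window.} Suppose that $s^*<\infty$. For $s<s^*$ we have $V^{1/2}/\chi\to1/f(s)\ge1/f(s^*)>0$, with $f$ as in Corollary~\ref{cor:main}. By \eqref{eq:leb}, $V^{1/2}/\chi$ is Lipschitz in $s$, uniformly in $r$. So it stays bounded away from zero for some $s>s^*$, which is a contradiction. Hence $s^*=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The statement about $\chi_\T$ is the convergence of the second moment. The plateau follows from Proposition~\ref{prop:one} with $L=0$. Under $P_0$, the variable $|x|^2$ has density proportional to $e^{-By^2/4}$ on $(0,\infty)$. Its first two moments are $2(\pi B)^{-1/2}$ and $2/B$, which gives the last two claims.
\end{proof}

\end{document}
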